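\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\hf}{\tfrac12}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\fdeg}{fdeg}
\DeclareMathOperator{\Br}{Br}

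\begin{document}

\title[Supercuspidal representations, lattice points and $b$-functions]{On a characterization of supercuspidal representations by lattice points and $b$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A distinguished nilpotent element of a semisimple Lie algebra determines a prehomogeneous vector space. We prove that a local system on its open orbit is cuspidal if and only if it has a Bernstein--Sato polynomial given by the adjoint $\gamma$-factor. In particular, the formal degree of a supercuspidal unipotent representation whose parameter is trivial on the Weil group is read off from the roots of a $b$-function. The cuspidal local systems also correspond to the dominant lattice points of an explicit open polytope. Both criteria have the same form in all types.

For the inner forms of an unramified adjoint $p$-adic group, we show that such lattice points classify all supercuspidal representations of depth zero. They describe the sheaves attached to these representations by Zhu's categorical local Langlands correspondence.
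\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a non-archimedean local field whose residue field has $q$ elements, and let $\mathbf G$ be a connected semisimple $K$-group with dual group $G^\vee$. The local Langlands correspondence should label the discrete series of $\mathbf G$ and of its pure inner forms by pairs $(\varphi,\rho)$. Here
\[
\varphi:W_K\times\mathrm{SL}_2(\CC)\to{}^LG
\]
has finite centralizer $A_\varphi$, and $\rho$ is an irreducible representation of $A_\varphi$. The image of $\mathrm{SL}_2(\CC)$ lies in the semisimple group $H=C_{G^\vee}(\varphi(W_K))^\circ$. It determines a distinguished nilpotent element $e\in\fh$, and $\rho$ gives a local system on the orbit of $e$. The supercuspidal representations are expected to be those for which this local system is cuspidal in the sense of Lusztig \cite{Lu1,Lu3,AMS}.

The main numerical link between the two sides is the conjecture of Hiraga, Ichino and Ikeda \cite{HII}, which equates the formal degree with an adjoint $\gamma$-factor. Feng and Opdam \cite{FO} proved that this equation determines the parameter of a supercuspidal unipotent representation of a classical group, up to twists; see \cite{FOS} for general groups. They start from the observation that, outside type $\mathrm A$, such a formal degree is the reciprocal of a product of even cyclotomic polynomials.

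Their theorem recognizes a cuspidal parameter by comparing its $\gamma$-factor with a table of character degrees. It does not say which property of the parameter is responsible, or what the cyclotomic factors measure. Evenness alone is not enough, as the partition $[3,5,7]$ found in \cite{FO} shows. In this paper we give two intrinsic criteria, and we use one of them to classify the supercuspidal representations of depth zero.\\

Let $\fh=\bigoplus\fh_i$ be the Dynkin grading of $e$. The connected group $G_0\subset H$ with Lie algebra $\fh_0$ acts on $V=\fh_2$. The orbit of $e$ is open, its stabilizer $A$ is finite, and its complement is the zero set of the \emph{discriminant}
\[
f(v)=\det(\fh_0\to V,\ a\mapsto[a,v]).
\]
Let $\alpha$ run over the roots of $G_0$ and $\beta$ over the weights of $V$, and write $x_+=\max(x,0)$.

\begin{definition}\label{def:narrow}
A representation $U$ of $G_0$ is \emph{narrow} if
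\begin{equation}\label{eq:narrow}
\pr\chi\nu<p(\nu):=\sum_\beta\pr\beta\nu_+-\sum_\alpha\pr\alpha\nu_+
\end{equation}
for every weight $\chi$ of $U$ and every nonzero cocharacter $\nu$ of a maximal torus.
\end{definition}

The irreducible narrow representations are thus indexed by the dominant lattice points of an open polytope. The function $p$ is the order of vanishing at infinity of $\prod(1-\alpha)/\prod(1-\beta)$. This quotient is the singular part of the $\mu$-function at the residual point of $e$, which is discarded when one takes the residue.

If an irreducible representation $\rho$ of $A$ occurs exactly once in an irreducible representation $U$ of $G_0$, then $f$ has a twisted Bernstein--Sato polynomial $b_{U,\rho}(s)$, see Section \ref{sub:b}. Let $m_j$ be the multiplicity in $\fh$ of the $\mathrm{SL}_2$-module of dimension $2j+1$, and put
\begin{equation}\label{eq:gamma}
\gamma_e(q)=\prod_{j\ge1}\Big(\frac{1-q^j}{1-q^{j+1}}\Big)^{m_j},\qquad
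\Gamma_e(s)=\prod_{j\ge1}\Big(\frac{\Gamma((j+1)s)}{\Gamma(js)}\Big)^{m_j}.
\end{equation}
Up to a sign and a power of $q$, the function $\gamma_e$ is the $\gamma$-factor of $\varphi$ on $\fh$. The rational function $B_e(s)=\Gamma_e(s+1)/\Gamma_e(s)$ carries the same information. Its zeros and poles lie in $(-1,0)$, and its order at a point $-a$ of this interval is the order of the pole of $\gamma_e$ at $e^{2\pi ia}$.

\begin{thm}\label{thm:main}
Let $H$ be a connected semisimple complex group, $e\in\fh$ a distinguished nilpotent element, and $\rho$ an irreducible representation of $A$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\rho$ is cuspidal.
\item[(b)] $\rho$ is the restriction of a narrow representation $U$ of $G_0$.
\item[(c)] For some irreducible representation $U$ of $G_0$ containing $\rho$ once, $b_{U,\rho}$ is a nonzero constant multiple of $B_e$.
\end{enumerate}
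The representation $U$ in \textup{(b)} is unique and satisfies \textup{(c)}, and every irreducible narrow representation occurs in this way.
\end{thm}

Combining this with the formula for unipotent formal degrees in \cite[Theorem 4.11]{Op}, for the Haar measure of \cite{FO}, we obtain:

\begin{cor}
Let $\mathbf G$ be split and adjoint. Let $\pi$ be a supercuspidal unipotent representation of an inner form of $\mathbf G$ whose parameter $(\varphi,\rho)$ is trivial on $W_K$. Let $U$ be the narrow extension of $\rho$, and let $-a_1,\dots,-a_n$ be the roots of $b_{U,\rho}$. Then
\[
\fdeg(\pi)=\frac{\dim U}{|A|}\,q^{n/2}\prod_{k=1}^n\big(1-e^{2\pi ia_k}q\big)^{-1}.
\]
\end{cor}

Definition \ref{def:narrow} makes sense for any semisimple parameter $\lambda:W_K\to{}^LG$. One replaces $G_0$ by the centralizer $G_\lambda$ of $\lambda$, and $V$ by
\[
V_\lambda=\{v\in\fg^\vee\mid \mathrm{Ad}\,\lambda(w)v=|w|v\text{ for all }w\in W_K\}.
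\]
The pairs $(\lambda,U)$ with $U$ irreducible and narrow are then in bijection with the cuspidal enhanced parameters (Theorem \ref{thm:general}). Our second result says that, in depth zero, they classify the supercuspidal representations.

\begin{thm}\label{thm:rep}
Let $\mathbf G$ be unramified and adjoint. There is a bijection $\pi\mapsto(\lambda,U)$ between
\begin{itemize}
\item the irreducible supercuspidal representations of depth zero of the inner forms $\mathbf G_b$, for $b\in H^1(K,\mathbf G)$, and
\item the $G^\vee$-orbits of pairs of a tame semisimple parameter $\lambda$ and an irreducible narrow representation $U$ of $G_\lambda$.
\end{itemize}
It is characterized by the property that Zhu's equivalence \cite{Zh} sends $\pi$ to the vector bundle $\cO\otimes U^*$ on $V_\lambda/G_\lambda$. In particular this equivalence matches the supercuspidal representations of depth zero bijectively with the tame cuspidal enhanced parameters.
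\end{thm}

Let us describe the closest earlier work. The scalar $b$-functions of the spaces $V$ of exceptional type are tabulated in \cite{Ki,Uk}. For the spaces attached to $\mathrm G_2(a_1)$, $\mathrm F_4(a_3)$ and $\mathrm E_8(a_7)$, Gyoja noticed a coincidence between these $b$-functions and generic degrees of finite Hecke algebras (cf.~\cite{Uk}). Condition (c) turns these three instances into a criterion valid in all types. Sommers \cite{So} showed, case by case, that every $\rho$ extends to $G_0$. Inequalities like \eqref{eq:narrow} come from invariant theory \cite{St,SV} and from the theory of window categories \cite{BPT}.

Zhu \cite{Zh} proved that supercuspidal representations of depth zero correspond to vector bundles; Theorem \ref{thm:rep} determines which bundles occur. Bertoloni Meli and Koshikawa \cite{BK} study Eisenstein functors and cuspidal sheaves on the stack of parameters. We have not been able to compare our results with theirs in detail. The equivalence of (a) and (b), and parts of Section \ref{sec:depth0}, may well overlap with that work, and we claim no priority where they do.\\

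The strategy of the proof is as follows. A weight estimate for equivariant $D$-modules and a degree bound for a Molien series show that irreducible narrow representations restrict to distinct cuspidal representations of $A$. This step and the implication from (c) to (a) are free of cases. For the other direction we go through Lusztig's list; we do not know a uniform argument. The delicate case is that of the spin groups, whose local systems have unbounded rank. There we evaluate an integral over the flag variety by means of a Weyl group symmetry. For Theorem \ref{thm:rep} we show that supercuspidality of a sheaf on the stack of parameters is a bound on its weights, which for vector bundles is \eqref{eq:narrow}.

We note two limits of these results. When $\varphi$ is not trivial on $W_K$, condition (c) accounts only for the part of the adjoint $\gamma$-factor coming from $\fh$. Also, we do not compare the bijection of Theorem \ref{thm:rep} with Lusztig's parameterization of unipotent representations.

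The paper is organized as follows. Section \ref{sec:conv} fixes notation. Section \ref{sec:list} states the classification for arbitrary parameters and lists the solutions. Section \ref{sec:narrow} contains the uniform arguments, and Section \ref{sec:flag} the flag integral. Theorem \ref{thm:main} is proved in Section \ref{sec:proof} and Theorem \ref{thm:rep} in Section \ref{sec:depth0}. Only the last section uses \cite{Zh}.

\section{Conventions and notations}\label{sec:conv}

\subsection{The prehomogeneous vector space}

We keep the notation of the Introduction. We put $n=\dim V=\dim G_0$ and write $j:V^\circ\to V$ for the open orbit. The group $G_0$ has finitely many orbits on $V$, and $A$ is the component group of $C_H(e)$. The discriminant $f$ transforms under $G_0$ by the character $\delta=\sum\beta$. We have
\begin{equation}\label{eq:Delta}
p(\nu)=\hf\pr\delta\nu+\Delta(\nu),\qquad 2\Delta(\nu)=\sum_\beta|\pr\beta\nu|-\sum_\alpha|\pr\alpha\nu|.
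\end{equation}
Since $p$ is linear on the cones of a rational fan, we may let $\nu$ be real in \eqref{eq:narrow}. If $\nu\ne0$ is central in $G_0$, then $\Delta(\nu)>0$.

\subsection{Cuspidal local systems}

We work with strongly $G_0$-equivariant coherent $D$-modules on $V$. These are regular holonomic. A representation $\rho$ of $A$ defines such a module $\cL_\rho$ on the affine variety $V^\circ$, with space of sections $\mathrm{Ind}_A^{G_0}\rho$.

A cocharacter $\nu\neq0$ defines a parabolic subgroup $P_0\subset G_0$ with Levi factor $L_0$ and nilradical $\fu_0$, and a decomposition $V=V^{<0}\oplus V^0\oplus V^{>0}$. Given an $L_0$-equivariant $D$-module $N$ on $V^0$, we pull it back to $V^{\ge0}$, extend it to $G_0\times^{P_0}V^{\ge0}$, and push it forward to $V$. The resulting complex is denoted by $\ind_\nu N$. We use two results of Lusztig \cite[4.4, 7.5]{Lu2}, recalled in \cite[1.2, 1.5]{LY}.
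\begin{itemize}
\item[(L1)] If $\rho$ is cuspidal, then $j_!\cL_\rho=j_*\cL_\rho$. We call these simple modules \emph{cuspidal}.
\item[(L2)] Every other simple module is, up to a shift, a direct summand of some $\ind_\nu N$ with $\nu\ne0$ and $N$ simple.
\end{itemize}

\subsection{$b$-functions and Gaussian integrals}\label{sub:b}

Choose Hermitian forms on $V$ and $U$ which are invariant under a maximal compact subgroup of $G_0$ containing $A$. For a polynomial $F$ on $V$, let $F^*(\partial)$ be obtained by conjugating its coefficients and replacing orthonormal coordinates by the corresponding derivatives.

Suppose that $\Hom_A(U,\rho)$ is spanned by one element $m_0$. The formula $m(ge)=m_0\circ U(g)^{-1}$ defines a multivalued function on $V^\circ$. It represents the unique copy of $U$ among the sections of $\cL_\rho$. The operator $f^{-s}f^*(\partial)f^{s+1}$ commutes with $G_0$, so
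\[
f^*(\partial)(f^{s+1}m)=b_{U,\rho}(s)\,f^sm
\]
for a polynomial $b_{U,\rho}$.

More generally, write $f=f_1\cdots f_r$ as a product of relative invariants, and let $t\in\CC^r$. Then $f_i^*(\partial)(f_if^tm)=b_i(t)f^tm$, where $f^t=\prod f_i^{t_i}$ and $b_i$ is a polynomial of degree at most $\deg f_i$. The Hilbert--Schmidt norm of $m$ is single valued, and for large real $t_i$ we put
\begin{equation}\label{eq:I}
I(t)=\int_V\prod_i|f_i(v)|^{2t_i}\,\|m(v)\|^2e^{-\|v\|^2}dv .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:rec}
I(t+1_i)=b_i(t)I(t),
\end{equation}
where $1_i$ is the $i$-th basis vector. Hence $I$ extends meromorphically to $\CC^r$.

We write $\Phi\approx\Psi$ if each translation by $1_i$ multiplies $\Phi/\Psi$ by a constant. Condition (c) for $U$ then reads
\begin{equation}\label{eq:goal}
I(s,\dots,s)\approx\Gamma_e(s).
\end{equation}
By the multiplication formula, $\Gamma(ks+c)\approx\prod_{i=0}^{k-1}\Gamma(s+(c+i)/k)$. If $m$ is a product of powers of the $f_i$, then $I$ is a translate of the integral with $m=1$. In that case the $b_i$ may be computed from nonnegative integral exponents.

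\section{Cuspidal Langlands parameters}\label{sec:list}

\subsection{The classification for arbitrary parameters}

To a parameter $\varphi$ we attach the semisimple parameter $\lambda(w)=\varphi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$. The parameters with a given $\lambda$ correspond to the $G_\lambda$-orbits in $V_\lambda$. If $\varphi$ is discrete, its orbit is the open one, and
\[
V_\lambda=V,\qquad G_\lambda^\circ=G_0,\qquad G_\lambda=G_0A_\varphi,\qquad A=G_0\cap A_\varphi .
\]
As in \cite{AMS}, a pair $(\varphi,\rho)$ is called \emph{cuspidal} if $\varphi$ is discrete and $\rho|_A$ is a sum of cuspidal representations.

\begin{thm}\label{thm:general}
Let $\mathbf G$ be semisimple and let $\lambda$ be any semisimple parameter. Let $\varphi$ correspond to the open orbit in $V_\lambda$. Then $U\mapsto(\varphi,U|_{A_\varphi})$ is a bijection from the irreducible narrow representations of $G_\lambda$ to the cuspidal enhanced parameters lying over $\lambda$.
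\end{thm}

\subsection{The list of solutions}\label{sub:list}

Let $H$ be simply connected and almost simple. We list the orbits which carry a cuspidal local system, following \cite{Lu1}. For each of them we exhibit as many irreducible representations $U$ as there are cuspidal local systems.

In the classical cases, let $W_1,\dots,W_r$ be the graded pieces of negative degree of the standard representation, in increasing order of degree. In the orthogonal cases, let $W_{r+1}=\CC^k$ be the piece of degree zero. Then $V=\bigoplus_{i\le r}\Hom(W_i,W_{i+1})$.

(i) Let $H=\mathrm{SL}_N$ and let $e$ be regular. For each $a\in(\ZZ/N)^\times$ we take the character $\sum_i\{ai/N\}\beta_i$. Here the $\beta_i$ are the simple roots, and the braces denote the fractional part.

(ii) Let $H$ be symplectic and let $e$ have partition $[2,4,\dots,2k]$. Then $r=k$, $\dim W_i=i$, and $V=\bigoplus_{i<k}\Hom(W_i,W_{i+1})\oplus S^2W_k^*$. We take the character $\delta/2=-\sum\det W_i$.

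(iii) Let $H$ be a spin group and let $e$ have partition $[1,3,\dots,2k-1]$. Then $r=k-1$ and $\dim W_i=i$. We take the character $\delta/2=-\sum_{i\le r}\det W_i$.

(iv) Let $H$ be a spin group and let $e$ have partition $[1,5,9,\dots]$ or $[3,7,11,\dots]$, with $k$ parts. Then $r=2k-2$ or $2k-1$, the dimensions of the $W_i$ are $1,1,2,2,3,3,\dots$, and $\delta=-\sum_{i\le r}\det W_i$. We take $U=(\delta/2)\otimes\tau$, where $\tau$ is the spin representation of $\mathrm{Spin}_k$ if $k$ is odd, and either half-spin representation if $k$ is even. Its weights are spin weights of $H$, so it is a representation of $G_0$.

(v) The exceptional cases are as follows, in Bourbaki's numbering. Each $U$ is a character, and it equals $\delta/2$ except in type $\mathrm E_6$, where $\delta=2\omega_4-\omega_1-\omega_6$.
\[
\small
\begin{array}{l|l|l|l|l}
e&V&U&m_1,m_2,\dots&\gamma_e^{-1}\\ \hline
\mathrm G_2(a_1)&S^3\CC^2&\omega_2&3,1&\Phi_2^2\Phi_3\\
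\mathrm F_4(a_3)&\CC^2\otimes S^2\CC^3&\omega_2&6,4,2&\Phi_2^4\Phi_3^2\Phi_4^2\\
\mathrm E_6(a_3)&(\CC^2)^{\otimes3}\oplus\CC^2\oplus\CC^2&\omega_4-\omega_1,\ \omega_4-\omega_6&3,3,2,2,2&\Phi_2^2\Phi_3^3\Phi_6^2\\
\mathrm E_7(a_5)&\CC^3\otimes\CC^2\otimes\CC^3\oplus(\CC^3)^*&\omega_4-\omega_7&6,4,5,3,3&\Phi_2^7\Phi_3^2\Phi_4^2\Phi_6^3\\
\mathrm E_8(a_7)&\CC^4\otimes\wedge^2\CC^5&\omega_5&10,10,10,6,4&\Phi_2^8\Phi_3^4\Phi_4^4\Phi_5^2\Phi_6^4
\end{array}
\]

\section{Narrow representations and equivariant $D$-modules}\label{sec:narrow}

No classification is used in this section.

\subsection{A weight estimate}

\begin{lemma}\label{lem:weight}
An irreducible narrow representation $U$ does not occur in $R\Gamma(V,\ind_\nu N)$.
\end{lemma}

\begin{proof}
Factor the map to $V$ through $G_0/P_0\times V$ and use the de Rham complex of $G_0/P_0$. It suffices to show that $U$ does not occur in the cohomology of the homogeneous sheaves with fibres $\wedge^i(\fg_0/\fp_0)^*\otimes E$, where, as an $L_0$-module,
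\[
E=\Gamma(V^0,N)\otimes S(V^{>0})^*\otimes S(V^{<0})\otimes\det V^{<0}.
\]
The multiplicity space of $U$ is computed by the $L_0$-invariants of
\[
\wedge^\bullet\fu_0^*\otimes U^*\otimes\wedge^i(\fg_0/\fp_0)^*\otimes E .
\]
The cocharacter $\nu$ acts trivially on $V^0$, hence on $\Gamma(V^0,N)$. So every $\nu$-weight of the last space is at most
\[
\max_\chi\pr\chi{-\nu}+\sum_\alpha\pr\alpha\nu_+-\sum_\beta\pr\beta{-\nu}_+=\max_\chi\pr\chi{-\nu}-p(-\nu)<0 .
\]
There are therefore no invariants.
\end{proof}

\subsection{A degree bound}

Let $\Lambda\subset V\oplus V^*$ be the scheme-theoretic zero fibre of the moment map. The proof of the next lemma follows Stanley's method \cite{St}.

\begin{lemma}\label{lem:molien}
If $U$ and $U'$ are narrow, then $\Hom_{G_0}(U,U'\otimes\cO(\Lambda))$ is concentrated in degree zero.
\end{lemma}

\begin{proof}
Let $M(t)$ be the Hilbert series of this space. As a set, $\Lambda$ is the union of the finitely many conormal bundles of the orbits, so it is Lagrangian. The Hamiltonian vector field of an invariant polynomial is tangent to $\Lambda$. Such a polynomial is therefore constant on every component of $\Lambda$, and each component contains $0$. Hence $\cO(\Lambda)^{G_0}$ is finite dimensional, and $M(t)$ is a polynomial. We must show that its degree is at most $0$.

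The scheme $\Lambda$ has codimension $n$ and is cut out by $n$ quadrics. Let $\gamma_1,\dots,\gamma_{2n}$ be the weights of $V\oplus V^*$. By the Koszul resolution and Weyl's formula, $M(t)$ is a linear combination of series $t^{2i}E_\eta(t)$ with $i\le n$, where
\[
E_\eta(t)=\sum t^{|x|},\qquad x\in\ZZ_{\ge0}^{2n},\quad \eta+\sum x_k\gamma_k=0,\quad |x|=\sum x_k.
\]
Here $\eta$ is the sum of a weight of $U^*\otimes U'$, a weight of $\wedge^i\fg_0$, and some distinct positive roots. Thus for $\nu\ne0$,
\[
\pr\eta\nu<p(\nu)+p(-\nu)+\sum_\alpha|\pr\alpha\nu|=\sum_k\pr{\gamma_k}\nu_+ .
\]
So $\eta$ lies in the interior of the zonotope $\sum[0,1]\gamma_k$, and $\eta=\sum c_k\gamma_k$ with $0<c_k<1$.

The vectors $y=x+c$ are the points of $c+\ZZ^{2n}$ in the cone $\{y\ge0\mid\sum y_k\gamma_k=0\}$. Partition this cone into relatively open simplicial cones with integral generators $v_l$. Then $E_\eta$ is a finite sum of terms
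\[
t^{|y|-|c|}\prod_l(1-t^{|v_l|})^{-1},\qquad y=\sum a_lv_l\in c+\ZZ^{2n},\quad 0<a_l\le1 .
\]
The vector $\sum v_l-y+c$ is integral and has positive coordinates. Hence each term has degree at most $-2n$ as a rational function, and $\deg M\le0$.
\end{proof}

\subsection{Two criteria for cuspidality}

\begin{prop}\label{prop:inj}
Let $U$ and $U'$ be narrow. Then every irreducible constituent of $U|_A$ is cuspidal, and $\Hom_A(U,U')=\Hom_{G_0}(U,U')$.
\end{prop}

\begin{proof}
Let $P_U=D_V\otimes_{\mathcal U(\fg_0)}U$. For every equivariant module $N$ we have $\Hom(P_U,N)=\Hom_{G_0}(U,\Gamma(V,N))$. In particular
\begin{equation}\label{eq:frob}
\Hom(P_U,j_*\cL_\rho)=\Hom_A(U,\rho).
\end{equation}
By (L2) and Lemma \ref{lem:weight}, every simple quotient of $P_U$ is cuspidal. A cuspidal module is projective, because it is of the form $j_!\cL_\rho$ and $A$ is finite. Splitting off simple quotients one at a time, we find that $P_U$ is a direct sum of cuspidal modules. The first claim now follows from \eqref{eq:frob}.

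The same formula gives $\dim\Hom_A(U,U')=\dim\Hom(P_U,P_{U'})$. The associated graded of $P_{U'}$ for the order filtration is a quotient of $U'\otimes\cO(\Lambda)$. By Lemma \ref{lem:molien}, this dimension is at most $\dim\Hom_{G_0}(U,U')$. The opposite inequality is clear.
\end{proof}

\begin{prop}\label{prop:clean}
If $b_{U,\rho}$ has no integral root, then $\rho$ is cuspidal.
\end{prop}

\begin{proof}
The module $N=j_*\cL_\rho$ is the union of the submodules $N_k$ generated by $f^kU$, for $k\in\ZZ$. For large $k$, $N_k$ lies in the simple socle $j_{!*}\cL_\rho$. The hypothesis gives $N_k=N_{k+1}$ for all $k$, so $N$ is simple.

Suppose that $\rho$ is not cuspidal. By (L2), the equivariant space $\mathrm{Ext}^\bullet(\ind_\nu N',N)$ is nonzero for some $\nu\neq0$ and some simple $N'$. It is finite dimensional, since it can be computed on $V^\circ=G_0/A$. On the other hand it equals $\mathrm{Ext}^\bullet_{L_0}(N',\mathrm{res}_\nu N)$, where $\mathrm{res}_\nu$ is hyperbolic restriction. The complex $\mathrm{res}_\nu N$ is semisimple by Braden's theorem \cite{Bra}. As $\nu$ is central in $L_0$ and acts trivially on $V^0$, this space is free over $H^\bullet(B\CC^\times)$. This is a contradiction.
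\end{proof}

\section{An integral over the flag variety}\label{sec:flag}

Give $\CC^k$ its standard symmetric and Hermitian forms. For a complete flag $F$, let $q_d(F)$ be the absolute value of the determinant of the symmetric form on $F_d$, computed in a unitary basis. If no $q_d(F)$ vanishes, there is an element $g_F\in\mathrm{Spin}_k(\CC)$ carrying the standard flag to $F$. It is unique up to the finite group $A_k$ lying over the diagonal matrices.

Let $\tau$ be either the trivial representation, in which case we put $\kappa=0$, or an irreducible spin or half-spin representation, in which case we put $\kappa=1/4$. In both cases $\tau|_{A_k}$ is irreducible. Define
\[
J(z)=\int\prod_{d=1}^{k-1}q_d(F)^{2z_d-1}\|\tau(g_F)\|^2\,dF ,
\]
for the $\mathrm U(k)$-invariant measure. We write $z_{cd}=z_c+\dots+z_d$, and regard these linear forms as the positive roots of type $\mathrm A_{k-1}$.

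\subsection{Radial parts}

Let $x$ be a standard complex Gaussian $d'\times d$ matrix with $d'\ge d$. Fix a flag in $\CC^d$, and let $\omega_c\in\wedge^c\CC^d$ be unit vectors representing it. By the Gram--Schmidt process, the image flag is uniformly distributed and independent of the norms $\|x\omega_c\|$. Moreover, with $l_{d+1}=0$,
\begin{equation}\label{eq:bartlett}
\mathbf E\prod_{c=1}^d\|x\omega_c\|^{2(l_c-l_{c+1})}=\mathrm{const}\cdot\prod_{c=1}^d\Gamma(l_c+d'-c+1).
\end{equation}

Consider the space of case (iii), and let $Q_d$ be the determinant of the symmetric form pulled back to $W_d$. It has degree $2d(k-d)$. We apply \eqref{eq:bartlett} successively to the maps $W_d\to W_{d+1}$, with $l_c=2z_{cd}-(d-c+1)$. This gives
\begin{equation}\label{eq:stair}
\int_V\prod_d|Q_d|^{2z_d-1}\|\tau(g_F)\|^2e^{-\|v\|^2}dv=\mathrm{const}\cdot J(z)\prod_{c\le d}\Gamma(2z_{cd}+1),
\end{equation}
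where $F$ is the flag formed by the images of the $W_d$. The left side is of the form \eqref{eq:I}, for the group $\prod\mathrm{GL}_d\times\mathrm{Spin}_k$ with generic stabilizer $A_k$ and for $U=\tau^*$. So $J$ is meromorphic.

\subsection{Evaluation of the integral}

\begin{prop}\label{prop:flag}
We have
\[
J(z)\approx\prod_{1\le c\le d<k}J_1(z_{cd}),\qquad J_1(z)=4^z\,\frac{\Gamma(z+\hf+\kappa)\Gamma(z+\hf-\kappa)}{\Gamma(2z+1)} .
\]
\end{prop}

\begin{proof}
Let $R=J/\prod J_1(z_{cd})$. We first show that $R$ is invariant under the Weyl group.

Fix $i$ and all members of the flag except $F_i$. The plane $F_{i+1}\cap F_{i-1}^\perp\simeq F_{i+1}/F_{i-1}$ has coordinates in which the quadratic form is $2xy$. Let $\eta$ be the quotient Hermitian form on this plane, rescaled to have determinant $1$. If $F_i$ corresponds to the line through $(x,y)$, then, with $q_0=q_k=1$,
\[
q_i=(q_{i-1}q_{i+1})^{1/2}\frac{|2xy|}{\eta(x,y)},\qquad \|\tau(g_F)\|^2=c_+|x/y|^{2\kappa}+c_-|x/y|^{-2\kappa}.
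\]
Here $c_\pm\ge0$ do not depend on the line. The second formula holds because moving the line multiplies $g_F$ on the right by an element of $\mathrm{Spin}_2(\CC)$, which has eigenvalues $(x/y)^{\pm\kappa}$ and orthogonal eigenspaces.

The integral over $F_i$ thus involves the two functions
\[
\phi_\pm(z_i,\eta)=\int_{\mathbf P^1}\Big(\frac{|2xy|}{\eta(x,y)}\Big)^{2z_i-1}|x/y|^{\pm2\kappa},
\]
taken for the probability measure defined by $\eta$. They converge for $\mathrm{Re}\,z_i>-1/4$. They are Poisson integrals, so as functions of $\eta$ in hyperbolic $3$-space they are eigenfunctions of the Laplacian with eigenvalue $4z_i^2-1$. Under the diagonal torus they transform by a character which is independent of $z_i$ and trivial on rotations.

Such an eigenfunction is the regular solution of an ordinary differential equation in the distance to the axis of the torus. It is therefore determined by its value at $\eta=1$. That value is a beta integral, equal to $J_1(z_i)/2$. Hence $\phi_\pm(z_i,\eta)/J_1(z_i)$ is even in $z_i$.

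The remaining exponents of $q_{i\pm1}$ depend only on $2z_{i\pm1}+z_i$, which is fixed by the simple reflection $s_i$. The whole integral converges absolutely if $\mathrm{Re}\,z_i>-1/4$ and the other $\mathrm{Re}\,z_d$ are large, because $c_\pm\phi_\pm$ is bounded by a negative power of $\prod_{d\ne i}q_d$. So $J(z)/J_1(z_i)$ is $s_i$-invariant. As $s_i$ permutes the other positive roots, $R$ is invariant.

Now $R$ is holomorphic and positive at the real points where $z_i\ge0$ and the other $z_d$ are large. So no hyperplane $z_i=a$ with $a\ge0$ occurs in the divisor of $R$. By invariance, the same holds for every hyperplane $z_{cd}=a$ with $a$ real. On the other hand, \eqref{eq:rec} and \eqref{eq:stair} give
\[
\frac{R(z+1_i)}{R(z)}=\frac{b(z)}{\prod_{c\le i\le d}(z_{cd}+\hf+\kappa)(z_{cd}+\hf-\kappa)}
\]
for a polynomial $b$ of degree at most $2i(k-i)$. The denominator must divide $b$, and it has degree $2i(k-i)$. Thus the quotient is constant.
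\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

By Proposition \ref{prop:inj}, restriction to $A$ is an injection from irreducible narrow representations to cuspidal representations. Since $B_e$ has no integral zero, Proposition \ref{prop:clean} shows that (c) implies (a).

All our notions are compatible with products. For a central quotient of $H$, one keeps those $U$ and $\rho$ on which the kernel acts trivially. So we may assume that $H$ is simply connected and almost simple. To finish the proof of Theorem \ref{thm:main}, it suffices to check that each $U$ in Section \ref{sub:list} is narrow and satisfies \eqref{eq:goal}. The injection is then a bijection, by counting.

\subsection{Linear groups}

In case (i), $G_0$ is a torus and \eqref{eq:narrow} defines the open cube $\sum(0,1)\beta_i$. So $U$ is narrow. We have $f=\prod x_i$ and $m=\prod x_i^{-\{ai/N\}}$, whence
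\[
I(s,\dots,s)\approx\prod_{i=1}^{N-1}\Gamma(s+i/N)\approx\Gamma(Ns)/\Gamma(s)=\Gamma_e(s).
\]

\subsection{Symplectic and spin groups}

\emph{Narrowness.} For a finite multiset $x$ of real numbers put $D(x)=\sum_{i<l}|x_i-x_l|$. Let $y$ have $\epsilon\in\{0,1\}$ more elements than $x$. Let $N(u)$ be the number of $y_l$ exceeding $u$, minus the number of $x_i$ exceeding $u$. Counting the pairs separated by $u$, we find
\[
\sigma(x,y):=\sum_{i,l}|x_i-y_l|-D(x)-D(y)=\int_\RR N(u)(N(u)-\epsilon)\,du\ \ge0 .
\]
Moreover $\sigma(x,0)=0$ only if $x=0$.

Let $x^{(i)}$ be the multiset of weights of $\nu$ on $W_i$, and let $y$ be the last of these, namely $x^{(k)}$ in case (ii) and $x^{(r+1)}$ otherwise. Since $\dim W_1=1$, formula \eqref{eq:Delta} becomes
\[
2\Delta(\nu)=\sum_i\sigma(x^{(i)},x^{(i+1)})+\sum_l|y_l|+
\begin{cases}\hf\sigma(y,-y)&\text{in case (ii)},\\ 0&\text{in cases (iii), (iv)}.\end{cases}
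\]
If $\Delta(\nu)=0$, then $y=0$, and then all $x^{(i)}$ vanish by descending induction. Thus $\Delta(\nu)>0$ for $\nu\neq 0$, which settles (ii) and (iii). In case (iv) the weights of $\tau$ are bounded by $\frac14\sum|y_l|\le\hf\Delta(\nu)$, so $U$ is narrow as well.\\

\emph{The $b$-functions.} Put $\{c\}=\Gamma(cs+\hf)\approx\Gamma(2cs)/\Gamma(cs)$. By \eqref{eq:gamma}, a factor $1+q^c$ of $\gamma_e^{-1}$ corresponds to a factor $\{c\}$ of $\Gamma_e$. The Clebsch--Gordan rule gives the following (these $\gamma$-factors are also computed in \cite[Sections 6.3 and 7]{FO}):
\begin{equation}\label{eq:target}
\Gamma_e\approx\prod_{c=1}^{k}\{c\}^{2(k-c)+1},\qquad
\prod_{c=1}^{k-1}\{c\}^{2(k-c)},\qquad
\prod_{c=1}^{r}\{c\}^{\lfloor(r+2-c)/2\rfloor}
\end{equation}
in cases (ii), (iii) and (iv) respectively. In each case we identify $f$ with a product of obvious relative invariants by comparing characters.

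In case (iii) we have $f=\prod Q_d$ and $m=f^{-1/2}$. So $I$ is the integral \eqref{eq:stair} with $\kappa=0$ and all $z_d=s$. Proposition \ref{prop:flag} gives $I\approx\prod_{c\le d<k}\{d-c+1\}^2$, as required.

In case (ii) we have $f=Q_1\cdots Q_k$, where now $Q_d$ is the determinant of the form $S\in S^2W_k^*$ pulled back to $W_d$. Again $m=f^{-1/2}$. Give $|Q_d|$ the exponent $2z_d-1$. The maps $W_d\to W_{d+1}$ contribute the same factors $\Gamma(2z_{cd}+1)$ as before. What remains is the Gaussian norm of a product of principal minors of $S$.

This product generates the $\mathrm{GL}_k$-module of signature $2l$, where $l_c=z_{ck}-(k-c+1)/2$. On that module the squared Gaussian norm is $\prod_c\Gamma(l_c+(k-c)/2+1)$ times the squared $L^2$-norm on symmetric unitary matrices, up to a constant and the scaling of the Gaussian \cite[Section 3]{FK}. The latter squared norm is $J(z)$, with $\kappa=0$. Hence
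\[
I\approx\prod_{c\le d<k}\{d-c+1\}^2\prod_{c=1}^k\{k-c+1\},
\]
in agreement with \eqref{eq:target}.

In case (iv) there are square maps $W_i\to W_{i+1}$ of sizes $d=1,\dots,k'$, where $k'=r-k+1$. They alternate with maps $\CC^d\to\CC^{d+1}$ for $d<k$. The discriminant is the product of the determinants of the square maps and of the $Q_d$, where $Q_d$ is computed on the source of $\CC^d\to\CC^{d+1}$. We have $\|m\|^2=|f|^{-1}\|\tau^*(g_F)\|^2$.

By \eqref{eq:bartlett} with $l_c=s-\hf+(d-c)(2s-1)$, the square map of size $d$ contributes $\prod_{c\le d}\{2(d-c)+1\}$. The other maps and the flag integral together contribute \eqref{eq:stair} with $\kappa=1/4$ and all $z_d=s$. By Proposition \ref{prop:flag} this is
\[
\prod_{c\le d<k}\Gamma(z_{cd}+\tfrac14)\Gamma(z_{cd}+\tfrac34)\approx\prod_{c\le d<k}\{2(d-c+1)\}.
\]
So $\{2i+1\}$ occurs $k'-i$ times and $\{2i\}$ occurs $k-i$ times. For both values of $r$ this is \eqref{eq:target}.

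\subsection{Exceptional groups}

\emph{Narrowness.} We may assume that $\nu$ is dominant and not central in $G_0$. We write its weights on the tensor factors of $V$ in decreasing order. We bound $\sum|\pr\beta\nu|$ from below by $\sum\varepsilon_\beta\pr\beta\nu$ with $|\varepsilon_\beta|\le1$.

For $\mathrm G_2$, let $x>0$ be the value of the positive root on $\nu$. Then $\sum|\pr\beta\nu|\ge4x$, so $2\Delta\ge2x$.

For $\mathrm F_4$ the weights are $a_i+b_k+b_l$ with $k\le l$. Take $\varepsilon=1$ for $kl=11,12$, take $\varepsilon=-1$ for $kl=23,33$, and take $\varepsilon=(-1)^{i-1}$ otherwise. This gives $2\Delta\ge2(b_1-b_3)$. If $b$ is constant, then $2\Delta\ge4(a_1-a_2)$.

For $\mathrm E_7$ the weights are $a_i+b_k+c_l$ and $-c_l$. On the first kind take $\varepsilon$ to be the sign of $4-i-l$, and $\varepsilon=(-1)^{k-1}$ if $i+l=4$. This gives $2\Delta\ge b_1-b_2+\sum|c_l|$. If the right side vanishes, then $2\Delta\ge2(a_1-a_3)$.

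For $\mathrm E_8$ the weights are $a_i+b_k+b_l$ with $k<l$. We choose the four coefficients, for $i=1,\dots,4$, as follows:
\[
\small
\begin{array}{c|ccccc}
kl&12,13,23&14&15,24&25&34,35,45\\ \hline
\varepsilon&(1,1,1,0)&(1,1,1,-1)&(1,1,-1,-1)&(1,-1,-1,-1)&(0,-1,-1,-1)
\end{array}
\]
This gives $2\Delta\ge a_1-a_4$. If $a$ is constant, take $\varepsilon$ to be the sign of $6-k-l$, which gives $2\Delta\ge4(b_1-b_5)$.

In these four cases $\Delta(\nu)>0$, so $\delta/2$ is narrow.

For $\mathrm E_6$, let $\Sigma_1$ and $\Sigma_2$ be the sums of $|\pr\beta\nu|$ over the weights of $(\CC^2)^{\otimes3}$ and of $\CC^2\oplus\CC^2$. The character $U$ differs from $\delta/2$ by one sixth of the difference of the determinants of the two summands $\CC^2$. We must therefore show that
\[
\Big(\Sigma_1-\sum|\pr\alpha\nu|\Big)+\tfrac23\Sigma_2>0 .
\]
The weights in $\Sigma_1$ have the form $\beta_0+\hf(\pm\alpha_2\pm\alpha_3\pm\alpha_5)$. Taking for $\varepsilon$ the majority sign shows that the bracket is nonnegative. If $\Sigma_2=0$, then $\alpha_3$ and $\alpha_5$ vanish on $\nu$, and the bracket is at least $2\pr{\alpha_2}\nu>0$.\\

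\emph{The $b$-functions.} For $\mathrm G_2$, $\mathrm F_4$ and $\mathrm E_8$, the polynomial $f$ is irreducible and $b_{U,\rho}(s)=b_f(s-\hf)$, where $b_f$ is the ordinary $b$-function. Put $[a]=(s+1-a)(s+1+a)$. By the table in \cite{Ki}, $b_f$ equals, up to a constant,
\[
(s+1)^2[\tfrac16],\qquad (s+1)^4[\tfrac16]^2[\tfrac14]^2,\qquad
(s+1)^8[\tfrac16]^4[\tfrac14]^4[\tfrac1{10}]^2[\tfrac3{10}]^2[\tfrac13]^4
\]
in the three cases. After the shift, the factors $s+1$, $[\frac16]$, $[\frac14]$, $[\frac1{10}][\frac3{10}]$ and $[\frac13]$ correspond to $\Phi_2,\Phi_3,\Phi_4,\Phi_5$ and $\Phi_6$. This agrees with the last column of the table in Section \ref{sub:list}.

For $\mathrm E_6$ and $\mathrm E_7$ we need the integral $I_0(t)$ defined by \eqref{eq:I} with $m=1$. It is determined in \cite{Uk}, and we recover it from the following standard facts \cite{Sa,Uk}.
\begin{itemize}
\item One has $I_0\approx\prod\Gamma(\ell(t)+c)$ with primitive integral linear forms $\ell$. These forms are read off from the leading terms $f_i\cdot f_i^*(d\log f^t)$ of the $b_i$.
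\item By the functional equation, the constants $c$ attached to a form $\ell$ are symmetric about $(\ell(1,\dots,1)+1)/2$.
\item At a point where only $f_i$ vanishes, the local $b$-function of $f_i$ divides $b_i$.
\end{itemize}
The leading terms may be computed on the fixed space $V^A$. Suppose that the $f_i$ are monomials there. Then a coordinate with exponent $k\ell(t)$ in $f^t$ accounts for $k$ factors with form $\ell$.

For $\mathrm E_6$ we have $f=f_0f_1f_2$. Here $f_0$ is the hyperdeterminant of the tensor, and $f_1,f_2$ are the determinants of its contractions with the two vectors. On $V^A$ they are $x_1x_2x_3x_4$, $u^2x_1x_2$ and $w^2x_1x_3$. Symmetry, and the fact that $t_i+1$ divides $b_i$, give
\[
I_0\approx\Gamma(t_1+1)^2\,\Gamma(t_2+1)^2\,\Gamma(t_0+1)\,\Gamma(t_0+t_1+\tfrac32)\,\Gamma(t_0+t_2+\tfrac32)\,\Gamma(t_0+t_1+t_2+2).
\]
Up to interchanging $f_1$ and $f_2$, we have $m=f_0^{-1/2}f_1^{-1/3}f_2^{-2/3}$. Hence
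\[
I\approx\Gamma(s+\tfrac23)^2\,\Gamma(s+\tfrac13)^2\,\Gamma(s+\hf)\,\Gamma(2s+\tfrac23)\,\Gamma(2s+\tfrac13)\,\Gamma(3s+\hf),
\]
which corresponds to $\Phi_2^2\Phi_3^3\Phi_6^2$.

For $\mathrm E_7$, an element of $V$ is a pencil of $3\times3$ matrices together with a vector $v$, and $f=f_1f_2$ with factors of degrees $12$ and $9$. For the pencil $(1,X)$, $f_1$ is the discriminant of the characteristic polynomial of $X$, and $f_2=\det(v,Xv,X^2v)$. On $V^A$ they are $(xyz)^4$ and $u^3x^2y^4$. So the forms $t_2$, $t_1$, $t_1+t_2$ and $2t_1+t_2$ occur $3,4,4$ and $2$ times.

Where $f_1\ne0$, the function $f_2$ is locally a product of three coordinates. So the three constants of $t_2$ equal $1$. Setting $t_2=0$, the other factors must produce the $b$-function of $f_1$, which by \cite{Ki} is
\[
(s+1)^4(s+\tfrac32)^4(s+\tfrac43)(s+\tfrac53)(s+\tfrac56)(s+\tfrac76).
\]
At a regular nilpotent $X$ with a cyclic vector $v$, we have $f_2\ne0$ and $f_1$ has a cusp. So $\frac56$ and $\frac76$ are constants of $t_1$. Symmetry now leaves one possibility:
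\begin{multline*}
I_0\approx\Gamma(t_2+1)^3\,\Gamma(t_1+1)^2\,\Gamma(t_1+\tfrac56)\,\Gamma(t_1+\tfrac76)\,\Gamma(2t_1+t_2+2)^2\\
\times\Gamma(t_1+t_2+\tfrac32)^2\,\Gamma(t_1+t_2+\tfrac43)\,\Gamma(t_1+t_2+\tfrac53).
\end{multline*}
At $t_1=t_2=s-\hf$ this corresponds to $\Phi_2^7\Phi_3^2\Phi_4^2\Phi_6^3$. The proof of Theorem \ref{thm:main} is complete.\qed

\subsection{Arbitrary parameters}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that $\varphi$ is not discrete. Then no cuspidal parameter lies over $\lambda$. Also, a point of the open orbit is fixed by some cocharacter $\nu\ne0$, so $V_\lambda$ is a $\nu$-equivariant quotient of $\mathrm{Lie}(G_\lambda)$. Hence $p(\pm\nu)\le0$, and there is no nonzero narrow representation.

Suppose that $\varphi$ is discrete. Taking $A_\varphi$-invariants in Proposition \ref{prop:inj} gives $\Hom_{A_\varphi}(U,U')=\Hom_{G_\lambda}(U,U')$. So our map is well defined and injective. Let $(\varphi,\rho)$ be cuspidal. By Theorem \ref{thm:main}, $\rho|_A$ contains $U_0|_A$ for a narrow representation $U_0$ of $G_0$. Then $\rho$ occurs in $\mathrm{Ind}_A^{A_\varphi}U_0$, which is the restriction of the narrow representation $\mathrm{Ind}_{G_0}^{G_\lambda}U_0$. So $\rho$ is the restriction of one of its irreducible summands.
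\end{proof}

\section{Supercuspidal representations of depth zero}\label{sec:depth0}

In this section $\mathbf G$ is unramified and adjoint. We identify $\CC$ with $\overline{\mathbf Q}_\ell$. Let $\theta$ be the action of Frobenius on the pinned group $(G^\vee,B,T)$. Positive roots are those of $B$. Parabolic and Levi subgroups are standard and $\theta$-stable, and $\nu$ denotes a nonzero dominant $\theta$-fixed cocharacter of $T$, with centralizer $M_\nu$.

\subsection{Weights of coherent sheaves}

For a parabolic or Levi subgroup $P$, put $Y_P=P\times P$. Let $X_P$ be the derived fibre over $1$ of the map
\[
Y_P\to P,\qquad (g,t)\mapsto g\theta(t)g^{-1}t^{-q},
\]
and let $\cX_P=X_P/P$. We omit the subscript when $P=G^\vee$. Then $\cX$ is the stack of tame parameters. If $P$ is parabolic with Levi factor $M$, pullback and pushforward along $\cX_M\leftarrow\cX_P\to\cX$ define a functor $\Eis_M$ between bounded coherent derived categories.

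We view $\cF\in D^b(\cX)$ as an equivariant complex on the smooth variety $Y$. The fixed locus of $\nu$ in $Y$ is $Y_{M_\nu}$. Let $d(\nu)$ be the sum of the positive weights of $\nu$ on $\fg^\vee$, and put
\[
w_\cF(\nu)=\big(\text{largest weight of $\nu$ on the derived restriction of $\cF$ to }Y_{M_\nu}\big)-d(\nu).
\]
This is $-\infty$ if the restriction vanishes.

\begin{lemma}\label{lem:ct}
Let $M=M_\nu$. Then $w_\cF(\nu)$ is the largest $a$ such that $\Hom^\bullet(\Eis_M\mathcal A,\cF)\ne0$ for some $\mathcal A\in D^b(\cX_M)$ of pure $\nu$-weight $a$.
\end{lemma}

\begin{proof}
Let $\fu$ be the nilradical of $\fp$, and put $X'=X\times_YY_P$. The right adjoint of $\Eis_M$, with values in quasi-coherent complexes, is a composite of three functors.

The first is $!$-pullback to $X'/P$, along a base change of the projective morphism $Y_P/P\to Y/G^\vee$. On $\cO(Y_P)$-modules it gives $E=\cF|_{Y_P}\otimes\omega$, where $\omega$ is the relative dualizing complex. On $Y_M$ the weight of $\omega$ is that of $\det(\fg^\vee/\fp)$, namely $-d(\nu)$. The ring $\cO(Y_P)$ is graded in degrees $\le0$, with $\cO(Y_M)$ in degree zero. So the largest weight of $E$ is $w_\cF(\nu)$.

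The second is $!$-pullback along $X_P\to X'$. This map is a base change of $\{1\}\to P\times_{G^\vee}\{1\}$, whose target is the spectrum of the exterior algebra on $(\fg^\vee/\fp)^*$. The result is therefore filtered by the complexes $E\otimes S^i(\fg^\vee/\fp)[-2i]$.

The third is $\fu$-cohomology, which introduces factors $\wedge^i\fu^*$.

For $i>0$ all the new factors have negative weights. So the adjoint of $\cF$ has largest weight $w_\cF(\nu)$. Its part of that weight receives a nonzero map from a shift of $\cO\otimes W$, for some representation $W$ of $M$ of that weight.
\end{proof}

\subsection{The categorical correspondence}

Let $\widetilde W=X^*(T)\rtimes W$ act on $E=X^*(T)\otimes\RR$, with base alcove $C$. Let $\Br$ be its braid group, with standard elements $T_w$. It is generated by the $T_s$, for the finite simple reflections $s$, and by the Bernstein elements $\Theta_\mu$, where $\Theta_\mu=T_\mu$ for $\mu$ dominant. For a Levi subgroup $M$ we have $\widetilde W_M$, an alcove $C_M\supset C$, and elements $T_w^M\in\Br_M$. There is a homomorphism $\Br_M\to\Br$ preserving the $T_s$ and the $\Theta_\mu$.

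Call $w\in\widetilde W$ \emph{good} if $w\theta(x)=x+\eta$ for some $x\in\overline C$ and some $\eta$ fixed by the linear part of $w\theta$, such that every wall through $x$ is parallel to $\eta$. These are the elements $uy$ in which $y$ is straight, $y\theta$ normalizes a set $J$ of simple reflections, and $u$ lies in the finite group $W_J$ \cite{HN}.

We use the following results of Zhu \cite{Zh}. The first three hold for every unramified group. The second rests on \cite{He,HN}, and the third on the monodromic form of Bezrukavnikov's equivalence \cite{DT}. Shifts are ignored in (Z2) and (Z3).

\begin{itemize}
\item[(Z1)] The category $\mathcal D$ of compact tame sheaves on the stack of $\mathbf G$-isocrystals is glued along the Newton strata $i_b$, $b\in B(\mathbf G)$. The pieces are the derived categories of finitely generated depth zero representations of the groups $\mathbf G_b(K)$. The basic strata are closed. There is an equivalence $\LL:\mathcal D\to D^b(\cX)$.

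\item[(Z2)] Affine Deligne--Lusztig induction attaches to $\mathsf t\in\Br$ an object $R(\mathsf t)\in\mathcal D$, which depends only on the $\theta$-conjugacy class of $\mathsf t$. The objects $R(T_w)$ with $w$ good generate $\mathcal D$. Each lies in the image of $i_{b,!}$, where $b$ is the class of $w$, and $b$ is basic if and only if $\eta=0$. In that case $w=uy$ with $y$ of length zero, and $R(T_w)$ is compactly induced from the parahoric subgroup of type $J$ of $\mathbf G_b(K)$, acting on the cohomology of the Deligne--Lusztig covering variety of $u$.

\item[(Z3)] Let $S=B/B\times_{G^\vee/G^\vee}B/B$ be the Steinberg stack. Its base change along the map $(\theta,[q]):B/B\to B/B\times B/B$ is $\widetilde\cX=\cX\times_{G^\vee/G^\vee}B/B$. The object $\LL R(\mathsf t)$ is obtained from a kernel $K(\mathsf t)$ on $S$ by pullback to $\widetilde\cX$ and pushforward to $\cX$. The assignment $K$ is multiplicative for convolution. It sends $\Theta_\mu$ to the line bundle of weight $\mu$ on the diagonal, and the pair $T_s^{\pm1}$ to the structure sheaf and the dualizing sheaf of the component of $S$ indexed by $s$.

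\item[(Z4)] Let $b$ be basic and let $\pi$ be an irreducible supercuspidal representation of depth zero of $\mathbf G_b(K)$. Then $\LL(\pi)$ is a vector bundle on the closed substack $V_\lambda/G_\lambda\subset\cX$ attached to a discrete parameter.
\end{itemize}

From now on we identify $\mathcal D$ with $D^b(\cX)$, and likewise for Levi subgroups.

\begin{lemma}\label{lem:eis}
For $\mathsf t\in\Br_M$ we have $R(\mathsf t)\simeq\Eis_MR_M(\mathsf t)$, up to a shift.
\end{lemma}

\begin{proof}
Put $S_P=B/B\times_{P/P}B/B=S_M\times_{M/M}P/P$. Pullback and pushforward along $S_M\leftarrow S_P\to S$ are monoidal, by base change. The map $P/P\to M/M$ is smooth with trivial relative dualizing sheaf. So this functor preserves the kernels of the generators in (Z3), and it sends $K_M(\mathsf t)$ to $K(\mathsf t)$.

The base change of $S_P$ along $(\theta,[q])$ is $\cX_P\times_{\cX_M}\widetilde\cX_M$. Applying base change to $S_P\to S$, and then to $\widetilde\cX_M\to\cX_M$, gives the result.
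\end{proof}

\subsection{Conjugating braids into Levi subgroups}

Let $E_M\subset E$ be the space of $\theta$-fixed vectors orthogonal to the coroots of $M$. A \emph{pair} $(M,w)$ with \emph{slope} $\eta\in E_M$ consists of a Levi subgroup $M$ and an element $w\in\widetilde W_M$ such that $w\theta(x)=x+\eta$ for some $x\in\overline{C_M}$. It is \emph{dominant} if $\eta$ is dominant. Suppose that $M\subset L$. By (Z3), a $\theta$-fixed central cocharacter of $L$ acts on $R_L(T_w^M)$ through its pairing with $\eta$.

\begin{lemma}\label{lem:braid}
The braids $T_w^M$, for dominant pairs $(M,w)$, represent the same $\theta$-conjugacy classes as the braids $T_{w'}$ with $w'$ good, and the corresponding vectors $\eta$ are $W$-conjugate. Under this correspondence, the pairs with $\eta=0$ and $M\ne G^\vee$ match the elements $w'$ such that $w'\theta$ fixes a segment of $\overline C$ pointwise.
\end{lemma}

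\begin{proof}
We view $\Br$ as the orbifold fundamental group of the complement of the complexified walls. Then $T_w$ is represented by a segment from $C$ to $wC$, pushed off each wall by an imaginary part pointing in the direction of travel.

Consider the open subset of this complement on which all positive coroots outside $M$ have positive imaginary part. It is homotopy equivalent to the complement of the walls of $M$, and its inclusion induces $\Br_M\to\Br$.

Let $(M,w)$ be dominant. Moving $x$ along $E_M$, we may assume that it lies only on walls of $M$. Choose an alcove $zC\subset C_M$ with $x$ in its closure, and a point $x'\in zC$ close to $x$. Up to $\theta$-conjugacy, $T_w^M$ is represented by the segment from $x'$ to $w\theta(x')$, pushed into the above open subset. Since $\eta$ is dominant, this segment crosses a wall outside $M$ only in the direction in which the positive coroot increases. So it passes every wall on the side prescribed by its direction of travel. It therefore represents $T_{w'}$ with $w'=z^{-1}w\theta(z)$, and $w'$ is good. If $\eta=0$, then $w\theta$ fixes a neighbourhood of $x$ in $x+E_M$, and this neighbourhood lies in $\overline{zC}$.

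Conversely, let $w'$ be good. Conjugate by an element of $W$ to make $\eta$ dominant. Then $\eta$ is $\theta$-fixed, and the conjugate of $w'$ lies in $\widetilde W_M$, where $M$ is the centralizer of $\eta$. Conjugate further by $\widetilde W_M$ to move the image of $C$ into $C_M$. We arrive at the situation of the previous paragraph. If $w'\theta$ fixes a segment of $\overline C$, we argue in the same way with an interior point $x$ of the segment, using its direction in place of $\eta$ to define $M$.
\end{proof}

The first assertion of the lemma holds, with the same proof, for any Levi subgroup in place of $G^\vee$.

\subsection{Proof of the classification}

\begin{thm}\label{thm:window}
Let $\cF\in D^b(\cX)$.
\begin{enumerate}
\item[(i)] $\cF$ is supported on the basic strata if and only if $w_\cF(\nu)\le0$ for all $\nu$.
\item[(ii)] $\cF$ is a direct sum of shifts of supercuspidal representations on the basic strata if and only if $w_\cF(\nu)<0$ for all $\nu$.
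\end{enumerate}
\end{thm}

\begin{proof}
Let $\Sigma$ be the set of pairs $(M,w)$ with $\Hom^\bullet(R(T_w^M),\cF)\ne0$. By Lemmas \ref{lem:ct} and \ref{lem:eis},
\begin{equation}\label{eq:bound}
\pr\eta\nu\le w_\cF(\nu)\qquad\text{if }(M,w)\in\Sigma\text{ and }M\subset M_\nu .
\end{equation}
For $\eta\in E_M$, the value $\pr\eta\nu$ does not change when $\nu$ is replaced by its average over the Weyl group of $M$. Hence the slopes in $\Sigma$ are bounded above in the dominance order. They also have bounded denominators.

We claim that if $w_\cF(\nu)\ge0$, then $\Sigma$ contains a dominant pair with $\pr\eta\nu\ge w_\cF(\nu)$, and with $\eta\ne0$ or $M\ne G^\vee$.

Apply (Z2) and Lemma \ref{lem:braid} to $M_\nu$. Together with Lemmas \ref{lem:ct} and \ref{lem:eis}, they give a pair $(M,w)\in\Sigma$ with $M\subset M_\nu$, whose slope $\eta$ is dominant for $M_\nu$ and satisfies $\pr\eta\nu=w_\cF(\nu)$. If $\eta$ is dominant, we are done. Otherwise $\eta\not\le0$. Indeed, if $\eta\le0$, then $\pr\eta\nu=0$, so $\eta$ lies in the span of the roots of $M_\nu$, and being dominant for $M_\nu$ it is zero.

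Let $L$ be generated by $M$ and the simple roots whose coroots are negative on $\eta$. The object $R_L(T_w^M)$ lies in the thick subcategory generated by the $L$-dominant pairs whose slope $\eta'$ has the same projection to $E_L$ as $\eta$. By Lemma \ref{lem:eis}, one of these pairs lies in $\Sigma$. The slope $\eta$ is antidominant for $L$ and does not lie in $E_L$, so $\eta'>\eta$. We repeat this step. It stops after finitely many rounds at a dominant pair, whose slope is nonzero because it exceeds $\eta$. This proves the claim.

By \eqref{eq:bound} and the claim, $w_\cF\le0$ if and only if $\Sigma$ contains no dominant pair of nonzero slope. By Lemma \ref{lem:braid}, this means that $\Hom^\bullet(R(T_w),\cF)=0$ for all good $w$ whose class $b$ is not basic. Those of a given class $b$ generate the image of $i_{b,!}$, as one sees by applying $i_b^*$ to the generators in (Z2). So the condition says that $i_b^!\cF=0$ for all non-basic $b$. This proves (i).

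Now let $\cF$ be supported on the basic strata. In the same way, $w_\cF<0$ if and only if $\Sigma$ contains no pair with $\eta=0$ and $M\ne G^\vee$. By Lemma \ref{lem:braid} and (Z2), these pairs give the compact inductions of Deligne--Lusztig cohomology from the non-maximal parahoric subgroups. Every irreducible representation of a finite reductive group occurs in such a cohomology group \cite{DL}. So the condition says that the cohomology of $\cF$ has no nonzero vector fixed by the pro-unipotent radical of a non-maximal parahoric subgroup. In depth zero this characterizes the supercuspidal representations \cite{MP}. As $\mathbf G$ is semisimple, they form a semisimple category, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
Let $\lambda$ come from a tame discrete parameter. The centre of $G_\lambda$ contracts $V_\lambda$ to the origin. Hence every vector bundle on $V_\lambda/G_\lambda$ has the form $\cF=\cO\otimes U^*$ for a unique representation $U$, and it is indecomposable if and only if $U$ is irreducible.

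On $Y$, this sheaf is a vector bundle on the smooth closed subvariety $Z=G^\vee\times^{G_\lambda}V_\lambda$. Its derived fibre at a point of $V_\lambda\subset Z$ is $U^*\otimes\wedge^\bullet N^*$, where $N$ is the normal space. As a virtual representation of the stabilizer of that point,
\[
N=\fg^\vee+\mathrm{Lie}(G_\lambda)-V_\lambda .
\]
A point of $Z$ fixed by $\nu$ is conjugate to a point of $V_\lambda$, and this conjugation carries $\nu$ to a cocharacter $\nu'$ of $G_\lambda$. Every nonzero cocharacter of $G_\lambda$ arises in this way, since it commutes with an element of $G^\vee\theta$. The largest weight of $\nu'$ on the fibre is
\[
\max_\chi\pr\chi{-\nu'}+d(\nu)+\sum_\alpha\pr\alpha{-\nu'}_+-\sum_\beta\pr\beta{-\nu'}_+
=d(\nu)+\max_\chi\pr\chi{-\nu'}-p(-\nu').
\]
Thus $w_\cF<0$ if and only if $U$ is narrow.

Let $\pi$ be irreducible supercuspidal of depth zero. By (Z4) and Theorem \ref{thm:window}, we have $\LL(\pi)=\cO\otimes U^*$ with $U$ irreducible and narrow. The pair $(\lambda,U)$ determines $\pi$, because $\LL$ is an equivalence.

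Conversely, let $\lambda$ be tame and let $U$ be irreducible and narrow. By Theorem \ref{thm:general}, $\lambda$ comes from a discrete parameter. By Theorem \ref{thm:window}, the indecomposable object $\cO\otimes U^*$ is a shift of some $\LL(\pi)$, and the shift is zero by (Z4). This proves the bijection. The last assertion follows from Theorem \ref{thm:general}.
\end{proof}

\end{document}
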